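\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\BC{\mathbb{C}}\def\BF{\mathbb{F}}\def\BG{\mathbb{G}}\def\BH{\mathbb{H}}
\def\BP{\mathbb{P}}\def\BQ{\mathbb{Q}}\def\BT{\mathbb{T}}\def\BZ{\mathbb{Z}}
\def\CA{\mathcal{A}}\def\CC{\mathcal{C}}\def\CF{\mathcal{F}}\def\CH{\mathcal{H}}
\def\CI{\mathcal{I}}\def\CK{\mathcal{K}}\def\CL{\mathcal{L}}\def\CM{\mathcal{M}}
\def\CN{\mathcal{N}}\def\CO{\mathcal{O}}\def\CS{\mathcal{S}}\def\CW{\mathcal{W}}
\def\CZ{\mathcal{Z}}
\def\fg{\mathfrak{g}}\def\fm{\mathfrak{m}}\def\fR{\mathfrak{R}}
\def\bd{\mathbf{d}}
\def\GL{\mathrm{GL}}\def\Fr{\mathrm{Fr}}\def\JH{\mathrm{JH}}\def\ev{\mathrm{ev}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\sgn}{sgn}
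\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[BPS Lie algebras and tame local systems]{BPS Lie algebras and the number of tame $\ell$-adic local systems on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's conjecture on the number of irreducible $\ell$-adic local systems on a curve which are fixed by the powers of Frobenius, in every rank and genus and for arbitrary tame local monodromy. These numbers are integer combinations of powers of Weil numbers, and the coefficients add up to the Euler characteristic of the corresponding variety of irreducible complex local systems. The proof rests on a Lefschetz formula, which writes the Kac polynomial of a curve as a sum over Frobenius-fixed semisimple local systems. Each summand is a trace on a root space of the BPS Lie algebra of a quiver.
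\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For a quiver $Q$, the Kac polynomial $A_{Q,\bd}(q)$ counts absolutely indecomposable representations of dimension $\bd$ over $\BF_q$. It is the graded dimension of a root space $\fg_{Q,\bd}$ of the BPS Lie algebra \cite{Da}, and the generators of this Lie algebra count cuspidal functions \cite{BS,DHS}. Jindal and Negu\c{t} \cite{JN} used the stack of representations with a nilpotent endomorphism to describe the BPS Lie algebra by explicit polynomials.

Schiffmann \cite{Sc2} asked for a similar picture when the quiver is replaced by a curve. The Kac polynomials of a curve are known, again by counting objects with a nilpotent endomorphism \cite{Sc1,Me2}. By the Langlands correspondence, cuspidal functions now count irreducible $\ell$-adic local systems, whose number is the subject of a conjecture of Deligne \cite{De2}. We will show that the two counts on a curve are related by the BPS Lie algebras of quivers. Specifically, we obtain the following.

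\begin{itemize}[leftmargin=*]
\item The multiplicity of a semisimple local system as a fixed point of Frobenius is a trace on a root space $\fg_{Q,\bd}$ (Subsection \ref{sub:index}).
\item The sum of these multiplicities is the Kac polynomial of the curve, whatever the eigenvalues of the local monodromy are (Subsection \ref{sub:formula}).
\item Deligne's conjecture holds for all tame local monodromies (Subsection \ref{sub:induction}).
\end{itemize}

\subsection{Deligne's conjecture}
\label{sub:deligne}

Let $X_0$ be a smooth projective geometrically connected curve of genus $g$ over a field $\BF_q$ of characteristic $p$. Let $X$ be its base change to $\overline{\BF}_q$ and let $\Fr$ be the Frobenius endomorphism of $X$. Fix a finite $\Fr$-stable set $S\subset X$, possibly empty, and put $U=X\setminus S$. For every prime $\ell\neq p$ we fix an isomorphism $\overline{\BQ}_\ell\cong\BC$. The functor
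$$\phi=\Fr_*=(\Fr^*)^{-1}$$
permutes the tame $\overline{\BQ}_\ell$-local systems on $U$.

A \emph{local datum} $\fR$ of rank $n$ is a collection $(C_x)_{x\in S}$ of conjugacy classes in $\GL_n(\BC)$ whose eigenvalues are roots of unity of order prime to $p$. We write $\fR(x,\xi)$ for the partition which records the Jordan blocks of $C_x$ with eigenvalue $\xi$. The effect of $\phi$ on local monodromy is
$$\phi(x,\xi)=(\Fr(x),\xi^{1/q}).$$
Let $N_m(\fR)$ be the number of isomorphism classes of irreducible tame local systems on $U$ which have local monodromy $\fR$ and are fixed by $\phi^m$. Let $\CI(\fR)$ be the variety of irreducible complex local systems with local monodromy $\fR$ on a surface of genus $g$ with $|S|$ punctures.

A \emph{Lefschetz function} is a function of $m\geq1$ of the form
$$\nu(m)=a_1\beta_1^m+\dots+a_k\beta_k^m,$$
where $a_i\in\BZ$ and the $\beta_i$ are $q$-Weil integers. We set $\nu(0)=\sum a_i$.

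\begin{theorem}
\label{thm:main}
Let $\fR$ be any local datum fixed by $\phi$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Both $N_m(\fR)$ and $N_m(\fR)/|\mathrm{Pic}^0(X_0)(\BF_{q^m})|$ are Lefschetz functions of $m$.
\item The value $N_0(\fR)$ is the Euler characteristic of $\CI(\fR)$.
\end{enumerate}
\end{theorem}

The Lefschetz property of $N_m(\fR)$ and part (b) were conjectured in \cite[2.15]{De2}. We make no assumption on $p$, on the rank, on the eigenvalues or on the Jordan types, and the points of $S$ need not be rational. Deligne also predicts the Lefschetz property for wild ramification, and he proposes a topological meaning for the value at $0$ of the quotient in (a). We do not address these two questions.

\subsection{BPS Lie algebras and the Lefschetz formula}

Let $\rho$ be a semisimple local system of rank $n$, and let $t=(t_{x,j})_{x\in S,\,1\leq j\leq n}$ be an ordering of its eigenvalues at each point of $S$. In Subsection \ref{sub:fibers} we attach to $(\rho,t)$ a quiver $Q_{\rho,t}$ and an indivisible dimension vector $\bd_{\rho,t}$. The corresponding root space is the cohomology of a smooth Nakajima quiver variety, and Frobenius acts by permuting its tautological classes. The simplest case of our Lefschetz formula (Theorem \ref{thm:lefschetz}) is as follows.

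\begin{theorem}
\label{thm:intro lefschetz}
Suppose that $S$ is non-empty and consists of rational points. Fix any $t$ with $t_{x,j}^{q-1}=1$ and $\prod t_{x,j}=1$. The number of absolutely indecomposable parabolic bundles on $X_0$ of rank $n$ and fixed degree, with full flags at $S$, equals
$$\sum_{\rho}\Tr\left(\phi,\ \fg_{Q_{\rho,t},\bd_{\rho,t}}\right),$$
where $\rho$ runs over the $\phi$-fixed semisimple tame local systems with eigenvalues $t$.
\end{theorem}

If $\phi$ fixes each constituent of $\rho$, the corresponding summand is the value at $1$ of a Kac polynomial. It can thus be computed from the spaces of polynomials of \cite{JN}.

The idea of the proof is to deform $t$ to a generic point, where all local systems are irreducible. Frobenius-fixed eigenvalues are isolated in characteristic zero, but they may be congruent modulo $\ell$. We show that the sum above is an intersection number over a ring of $\ell$-adic integers, so it is preserved by such congruences. The sum is also independent of $\ell$, which allows us to use several primes in succession.

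\subsection{Relation to other work}

Drinfeld \cite{Dr1} treated rank $2$ with $S=\varnothing$. Deligne and Flicker \cite{DF} treated principal unipotent monodromy at two or more closed points, and Flicker \cite{Fl} treated one such point in rank $2$. Yu proved the conjecture for $S=\varnothing$ in all ranks \cite{Yu1}, and solved the counting problem for tame monodromy in rank $2$ \cite{Yu2}. Generic tame monodromy was treated by Arinkin (see \cite{De2}) and by Yu \cite{Yu3}. To our knowledge, the general tame case was open in every rank $n\geq3$. Yu's approach to the non-generic cases evaluates the spectral side of the Arthur--Lafforgue trace formula, which we never use.

Several of our ingredients have precedents. The use of de Jong's conjecture to control Frobenius-fixed points in deformation spaces is due to de Jong \cite{dJ} and Drinfeld \cite{Dr2}, and weights on these spaces were studied by Litt \cite{Li}. Deforming to a generic parameter is modeled on \cite{CBV}. Proposition \ref{prop:generic} is a version of the result of Arinkin and Yu, proved with the generic character argument of \cite{HLV1}. A quiver whose vertices are cusp forms appears in \cite{NSS}. The results of \cite{JN} motivate our formula, but the proofs do not depend on them.

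\section{Flagged local systems}

We construct a smooth family of moduli spaces over the torus of eigenvalues. We then identify its fibers over the character variety with central fibers of quiver varieties.

\subsection{Conventions}
\label{sub:conventions}

Traces on graded spaces are supertraces, and the cohomology of complex varieties has rational coefficients.

Let $\Gamma$ be the tame fundamental group of $U$. A lift of $(X,S)$ to characteristic zero gives a homomorphism with dense image
$$\pi=\Big\langle a_1,b_1,\dots,a_g,b_g,(\gamma_x)_{x\in S}\ \Big|\ \prod[a_i,b_i]\prod\gamma_x=1\Big\rangle\longrightarrow\Gamma .$$
It sends $\gamma_x$ to a generator of the tame inertia group at $x$, and we use these generators to define local monodromy. We need two classical facts.

\begin{itemize}[leftmargin=*]
\item An open subgroup of $\Gamma$ and its preimage in $\pi$ have the same pro-$\ell$ completion, for all $\ell\neq p$ \cite[XIII]{SGA}.
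\item An irreducible local system fixed by $\phi^m$ descends to $\BF_{q^m}$, uniquely up to twist, and the descent may be chosen pure of weight $0$. Irreducible local systems over $\BF_{q^m}$ correspond to cuspidal automorphic representations, compatibly with the local Langlands correspondence \cite{La}. In particular, $N_m(\fR)$ is finite and independent of $\ell$.
\end{itemize}

Fix the rank $n$. Adding points with trivial monodromy changes neither $N_m(\fR)$ nor $\CI(\fR)$. We will therefore assume that $S$ contains a closed point of $X_0$ of degree prime to $n$. In particular, $\pi$ is free. Let
$$J=S\times\{1,\dots,n\},\qquad W=\prod_{x\in S}S_n,\qquad \BT=\Big\{t\in\BG_m^J:\prod_{r\in J}t_r=1\Big\}.$$
A subset $B\subseteq J$ is \emph{balanced} if it has the same number of elements over every $x\in S$; this number is the rank of $B$. Let $\BT^\circ\subseteq\BT$ be the open set on which
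$$t_{x,j}\neq t_{x,j'}\ \text{ for }j\neq j',\qquad\prod_{r\in B}t_r\neq1\ \text{ for all balanced }B\neq\varnothing,J .$$
We call $t\in\BT(\BC)$ \emph{tame} if it has finite order prime to $p$. The group $W\rtimes\phi^{\BZ}$ acts on $J$, with $\phi$ acting by $\Fr$ on $S$. It acts on tame points by
$$(ft)_{f(r)}=t_r^{1/q^m}\qquad\text{for }f=w\phi^m .$$

Choose $\phi$-invariant integers $\theta_{x,1}<\dots<\theta_{x,n}$ such that $\theta(B)=\sum_{r\in B}\theta_r$ satisfies
$$\theta(J)=0,\qquad\theta(B)\neq0\ \text{ for all balanced }B\neq\varnothing,J .$$
This is possible. Indeed, suppose that $\theta(B)$ is proportional to $\theta(J)$ on invariant weights, with $B$ of rank $n'$. Then $B$ contains the fraction $n'/n$ of every $\phi$-orbit in $J$. Some orbit has size prime to $n$, so $n'\in\{0,n\}$.

\subsection{The moduli space}

A \emph{flagged representation} is an $n$-dimensional representation $V$ of $\pi$ with $\gamma_x$-stable full flags $V=F_x^0\supset\dots\supset F_x^n=0$. Its eigenvalue $t_{x,j}$ is the scalar by which $\gamma_x$ acts on the line
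$$\CL_{x,j}=F_x^{j-1}/F_x^j .$$
A subrepresentation $V'$ determines the balanced set $B(V')$ of those $(x,j)$ for which $V'\cap F_x^{j-1}\neq V'\cap F_x^j$. We call $V$ \emph{stable} if $\theta(B(V'))<0$ for all $V'\neq0,V$.

This is the stability condition of geometric invariant theory for the line bundle defined by $\theta$. There are no strictly semistable points, and the endomorphisms of a stable object are scalars. Hence \cite{Se} provides a moduli scheme $\CM$ over $\BZ$, over which the stable locus is a $\mathrm{PGL}_n$-torsor. It comes with maps
$$\ev:\CM\to\BT,\qquad\JH:\CM\to\CC=\Hom(\pi,\GL_n)/\!/\GL_n ,$$
where $\JH$ is projective. We write $\CM_t=\ev^{-1}(t)$.

The map $\ev$ is smooth. Indeed, pairs consisting of a matrix and an invariant flag form a smooth scheme over $\BG_m^n$. For fixed $t$, consider the differential of $\prod[a_i,b_i]\prod\gamma_x$. Its image is the annihilator, under the trace form, of the endomorphisms of the flagged representation. At a stable point, this is all of $\mathfrak{sl}_n$.

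Over $\BT^\circ$ every representation is irreducible, and the flags amount to an ordering of the eigenvalues. Thus $W$ acts on $\ev^{-1}(\BT^\circ)$. For $w\in W$, let
\begin{equation}
\label{eqn:Zw}
\CZ_w\subset\CM^{(w)}=\big\{(z',z)\in\CM\times\CM:\ w\cdot\ev(z')=\ev(z)\big\}
\end{equation}
be the closure of the graph of $w$. It is contained in $\CM\times_{\CC}\CM$. The scheme $\CM^{(w)}$ is smooth over $\BZ$, so $\CO_{\CZ_w}$ is a perfect complex on it.

\subsection{Fibers and quiver varieties}
\label{sub:fibers}

We work over $\BC$ for the rest of this section. Let $\rho=\bigoplus_{i=1}^kL_i^{\oplus m_i}$ be a point of $\CC$, with the $L_i$ irreducible and distinct. Its \emph{label} is the list $c=(\fR_i,m_i)_{i=1}^k$, where $\fR_i$ is the local monodromy of $L_i$. Put
$$Z_{\rho,t}=\JH^{-1}(\rho)\cap\CM_t,\qquad H_{\rho,t}=H^*(Z_{\rho,t}).$$
Choose $e_i\in\BC[\pi]$ which acts as a rank one idempotent on $L_i$ and as zero on the other constituents. If $\JH(V)$ is close to $\rho$, all eigenvalues of $e_i$ on $V$ are close to $0$ or $1$. Let $\CW_i\subseteq V$ be the sum of the generalized eigenspaces for the eigenvalues close to $1$. It has dimension $m_i$ and does not depend on the flags. The Chern classes of the $\CW_i$ and of the $\CL_r$ give a ring homomorphism
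\begin{equation}
\label{eqn:taut}
P_c=H^*\Big(B\big((\GL_{m_1}\times\dots\times\GL_{m_k}\times\BG_m^J)/\BG_m\big)\Big)\longrightarrow H_{\rho,t}.
\end{equation}

\begin{proposition}
\label{prop:fibers}
If $Z_{\rho,t}$ is non-empty, then it is the central fiber of a smooth Nakajima quiver variety, for a quiver $Q_{\rho,t}$ and an indivisible dimension vector $\bd_{\rho,t}$. In all cases the map \eqref{eqn:taut} is surjective, and its kernel depends only on $c$ and $t$.
\end{proposition}

\begin{proof}
We may assume that $t$ lists the eigenvalues of $\rho$. Consider the quiver with a central vertex carrying $g$ loops, and with a leg of $n-1$ vertices for every $x\in S$. A flagged representation gives a representation of its double. We place $V$ at the center, with loops $a_i$ and $b_i-a_i^{-1}$. Along the legs we place the $F_x^j$, with the inclusions and the maps $t_{x,j}^{-1}\gamma_x-1:F_x^{j-1}\to F_x^j$. This is a module over a multiplicative preprojective algebra $\Lambda$ whose parameters are determined by $t$ \cite{CBS}.

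The weights $\theta$ define a stability function which is positive at the vertices of the legs. A semistable module thus has no submodule supported on the legs, so its maps toward the center are injective. Therefore $\CM_t$ is the moduli space of semistable $\Lambda$-modules of this dimension in which the $a_i$ are invertible, and all of them are stable (compare \cite{Ya}).

The composition factors of a point of $Z_{\rho,t}$ are of two kinds.
\begin{itemize}[leftmargin=*]
\item For each $i$, there is the simple module with $L_i$ at the center and the image of $\prod_{h\leq j}(\gamma_x-t_{x,h})$ at the vertex $(x,j)$. Its multiplicity is $m_i$.
\item For any two consecutive occurrences $t_{x,j}=t_{x,j'}$ of an eigenvalue, there is a simple module of dimension $1$ at $(x,j),\dots,(x,j'-1)$ and $0$ elsewhere.
\end{itemize}
Denote these modules by $S_v$. The dimension vectors of the second kind are linearly independent. So all the vectors $\underline{\dim}\,S_v$, and all the multiplicities $d_v$, are determined by $c$ and $t$. Since the total dimension at the end of a leg is $1$, some $d_v$ equals $1$.

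We now use the local structure theorem for $2$-Calabi--Yau algebras \cite{BGV,KS}. It applies to $\Lambda$ when the quiver is connected and contains a cycle \cite{KS}, which we can arrange by adding a vertex of dimension $0$. It states that the completion of $\Lambda$ at the $S_v$ is Morita equivalent to the completed preprojective algebra of a quiver $Q_{\rho,t}$. The double of this quiver has
$$\dim\mathrm{Ext}^1(S_v,S_{v'})=2\delta_{vv'}-(\underline{\dim}\,S_v,\underline{\dim}\,S_{v'})$$
arrows from $v$ to $v'$, where $(\cdot,\cdot)$ is the symmetrized Euler form.

Hence $Z_{\rho,t}$ is the variety of stable nilpotent modules of dimension $\bd_{\rho,t}=(d_v)$ over this preprojective algebra. There are no strictly semistable nilpotent modules, so we may perturb the stability to a generic one without changing $Z_{\rho,t}$. The resulting quiver variety is smooth and retracts onto $Z_{\rho,t}$. By Kirwan surjectivity \cite{MN}, its cohomology is generated by the Chern classes of the tautological bundles $\CW_v$ (see \cite{DH} for the extension of this fact to all BPS cohomology).

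For $v$ of the first kind, $\CW_v$ is the corresponding $\CW_i$. The relations
$$[F_x^j]=\sum_v(\underline{\dim}\,S_v)_{x,j}\,[\CW_v]$$
in $K$-theory express the $[\CL_r]$ in terms of the $[\CW_v]$. By linear independence, they also express all the $[\CW_v]$ in terms of the $[\CL_r]$ and the $[\CW_i]$. So \eqref{eqn:taut} is surjective. The quiver, the dimension vector, the stability function and the relations above depend only on $c$ and $t$, and therefore so does the kernel.
\end{proof}

Up to the normalization of the grading, we have $H_{\rho,t}\cong\fg_{Q_{\rho,t},\bd_{\rho,t}}$ by \cite{CBV,Da}. This is the identification used in Theorem \ref{thm:intro lefschetz}.

\subsection{The Weyl group action}
\label{sub:weyl}

Embed the germ of $\CC$ at $\rho$ in a Hermitian vector space, with $\rho$ at the origin, and let
\begin{equation}
\label{eqn:tube}
B_{\epsilon,s}=\{z\in\CM_s:\ |\JH(z)|\leq\epsilon\}.
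\end{equation}
For small $\epsilon$, the set $B_{\epsilon,t}$ is a compact manifold with boundary, whose cohomology is $H_{\rho,t}$. Since $\ev$ is smooth, the $B_{\epsilon,s}$ form a trivial fiber bundle for $s$ close to $t$. For $s\in\BT^\circ$, any $w\in W$ identifies $B_{\epsilon,s}$ with $B_{\epsilon,ws}$. We obtain isomorphisms
\begin{equation}
\label{eqn:weyl}
w:H_{\rho,t}\xrightarrow{\sim}H_{\rho,wt},\qquad\CW_i\mapsto\CW_i,\quad\CL_r\mapsto\CL_{w(r)} .
\end{equation}
They are induced by a $W$-equivariant structure on $\CS=R(\JH,\ev)_*\BQ$. Indeed, $\CS$ is semisimple by the decomposition theorem. The triviality above shows that none of its summands is supported over $\BT\setminus\BT^\circ$. Over $\BT^\circ$, the map $(\JH,\ev)$ is finite and $W$-equivariant. Up to a shift, $\CS$ is thus the intermediate extension of an equivariant perverse sheaf.

For a Young subgroup $W_\mu\subseteq W$ which fixes $t$, let
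$$H^\mu_{\rho,t}\subseteq H_{\rho,t}$$
be the subspace on which $W_\mu$ acts by the sign character. Write $\mu(x,\xi)$ for the partition formed by the sizes of the $W_\mu$-orbits over $x$ on which $t$ equals $\xi$.

\begin{lemma}
\label{lem:springer}
Let $\rho$ be irreducible, with eigenvalues $t$ and local monodromy $\fR$. Then $H^\mu_{\rho,t}=0$ unless each $\fR(x,\xi)$ is dominated by the transpose of $\mu(x,\xi)$. If equality holds for all $(x,\xi)$, then $\dim H^\mu_{\rho,t}=1$.
\end{lemma}

\begin{proof}
Stability is automatic, so $Z_{\rho,t}$ is the product of the Springer fibers of the Jordan types $\fR(x,\xi)$. The action \eqref{eqn:weyl} is the Springer action. For Jordan type $\lambda$, it gives the permutation module with Frobenius characteristic $h_\lambda$. Finally, $\langle h_\lambda,e_\mu\rangle$ vanishes unless $\lambda\leq\mu'$, and equals $1$ if $\lambda=\mu'$.
\end{proof}

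\section{The action of Frobenius}

In this section we let $\phi$ act on $\ell$-adic completions of $\CM$, and we compute the multiplicities of its fixed points. We deduce that their sum is invariant under congruences between eigenvalues.

\subsection{Deformation rings}
\label{sub:deformation}

Let $\CO$ be the ring of integers in a finite extension of $\BQ_\ell$, which we enlarge when necessary. Let $\varpi$ be a uniformizer and let $\kappa=\CO/\varpi$. Let $\bar\rho$ be a continuous semisimple $n$-dimensional representation of $\Gamma$ over $\kappa$, and let $R=R_{\bar\rho}$ be the completed local ring of $\CC_{\CO}$ at $\bar\rho$.

Since $\pi$ is free, $\CC$ is the scheme of $n$-dimensional determinants (pseudorepresentations) of $\pi$, so $R$ is the universal deformation ring of the determinant of $\bar\rho$ \cite{Ch}. Let $\CA$ be the Cayley--Hamilton quotient of $R[\pi]$. It is a finite $R$-module \cite{WE}, and its quotient by the radical is the image of $\kappa[\pi]$ under $\bar\rho$ \cite{Ch}. The kernel of $\bar\rho$ in $\pi$ therefore maps to the pro-$\ell$ group $1+\mathrm{rad}\,\CA$. By the first fact of Subsection \ref{sub:conventions}, the map $\pi\to\CA^\times$ extends to a continuous homomorphism
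$$\Gamma\longrightarrow\CA^\times .$$
Any representation of $\pi$ over an $R$-algebra, whose determinant is the one given by $R$, factors through $\CA$. So it extends canonically to $\Gamma$, with the same subrepresentations.

We may write $\phi\rho=\rho\circ\sigma$, where $\sigma$ is an automorphism of $\Gamma$ satisfying
$$\sigma(\gamma_{\Fr(x)})=c_x\gamma_x^{1/q}c_x^{-1}\qquad\text{for some }c_x\in\Gamma .$$
Composition with $\sigma$ gives an isomorphism $\phi:\Spec R_{\bar\rho}\to\Spec R_{\phi\bar\rho}$. For tame $t\in\BT(\CO)$, put
$$Y_{\bar\rho,t}=\CM_t\times_{\CC_{\CO}}\Spec R_{\bar\rho}.$$
This scheme is flat over $\CO$ and projective over $R_{\bar\rho}$. By taking $c_xF_x^\bullet$ as the new flag at $\Fr(x)$, we lift $\phi$ to an isomorphism
\begin{equation}
\label{eqn:phi Y}
\phi:Y_{\bar\rho,t}\xrightarrow{\sim}Y_{\phi\bar\rho,\phi t}.
\end{equation}
Here we use that $\theta$ is $\phi$-invariant.

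In particular, if $\rho$ is a semisimple tame $\ell$-adic local system, we obtain $\phi:H_{\rho,t}\xrightarrow{\sim}H_{\phi\rho,\phi t}$. This map sends $\CL_r$ to $\CL_{\phi(r)}$. It sends the bundle $\CW_i$ attached to $L_i$ to the one attached to $\phi L_i$. Indeed, on $Z_{\rho,t}$ the bundle $\CW_i$ is the image of a primitive idempotent of the fiber of $\CA$ at $\rho$, and this idempotent is determined up to conjugacy by $L_i$.

Together with \eqref{eqn:weyl}, this gives an action of $f=w\phi^m$ on $H_{\rho,t}$ whenever $\phi^m\rho=\rho$ and $ft=t$. It has finite order, because it permutes the tautological bundles.

\begin{definition}
For $f=w\phi^m$ with $m\geq1$, and for tame $t$ with $ft=t$, let
$$I(f,t)=\sum_{\phi^m\rho=\rho}\Tr(f,H_{\rho,t})\in\BZ .$$
\end{definition}

By Lafforgue's theorem, the sum is finite. By Proposition \ref{prop:fibers}, it is determined by the number of $\phi$-orbits of each length among irreducible local systems with each local datum. Thus $I(f,t)$ \emph{is independent of $\ell$}.

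\subsection{Finiteness and weights}

\begin{lemma}
\label{lem:finite}
Let $\ell$ be odd and suppose that $\phi^m\bar\rho=\bar\rho$. Then the fixed subscheme of $\phi^m$ in $\Spec R$ is finite over $\CO$.
\end{lemma}

\begin{proof}
Otherwise there is a non-constant continuous map $R\to\kappa'[[z]]$, with $\kappa'$ finite, which is invariant under $\phi^m$. It comes from a semisimple representation of $\CA$ over a finite extension of $\kappa'((z))$. This gives a continuous $\phi^m$-invariant representation of $\Gamma$.

Each absolutely irreducible constituent is fixed by some $\phi^a$, so it extends to the Weil group over $\BF_{q^a}$. The matrix of Frobenius normalizes a compact absolutely irreducible group, so its powers are bounded modulo scalars. After a finite extension of the coefficients and a rescaling, the constituent therefore extends to the arithmetic fundamental group.

De Jong's conjecture \cite{dJ}, proved for $\ell\neq2$ in \cite{Ga}, states that such a representation has finite image on the geometric fundamental group. Thus the characteristic polynomials of all elements of $\pi$ are constant in $z$. Their coefficients generate $R$ topologically, and we have a contradiction.
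\end{proof}

\begin{lemma}
\label{lem:weights}
Let $\rho$ be a semisimple tame local system fixed by $\phi^m$. All eigenvalues of $\phi^m$ on the Zariski tangent space of $\CC_{\BC}$ at $\rho$ have absolute value less than $1$.
\end{lemma}

\begin{proof}
We follow the argument of \cite{Li}. After replacing $m$ by a multiple, all the constituents of $\rho$ descend to $\BF_{q^m}$ as pure sheaves of weight $0$. Filter the completed local ring of $\CC_{\BC}$ at $\rho$ by the order of vanishing along the closed orbit of $\rho$ in $\Hom(\pi,\GL_n)$. By Luna's slice theorem, this filtration defines the adic topology, and its associated graded ring is
$$\mathrm{Sym}\big(H^1(\pi,\End\rho)^\vee\big)^{\Aut\rho}.$$
By Subsection \ref{sub:deformation}, $\phi^m$ acts on the formal neighborhood of the orbit, so it preserves the filtration. For the same reason, we have
$$H^1(\pi,\End\rho)=H^1(\Gamma,\End\rho)\subseteq H^1(U,\End\rho).$$
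On the last space, $\phi^{-m}$ is the geometric Frobenius, and its weights are at least $1$ by \cite[3.3.5]{De1}.
\end{proof}

\subsection{The local index}
\label{sub:index}

Let $f=w\phi^m$ fix the tame point $t$, and suppose that $\phi^m\bar\rho=\bar\rho$. By \eqref{eqn:Zw} and \eqref{eqn:phi Y}, we have a morphism $(\phi^m,1):Y_{\bar\rho,t}\to\CM^{(w)}$. Consider the perfect complex
$$\CK_{\bar\rho,t}=L(\phi^m,1)^*\CO_{\CZ_w}.$$
Its support lies over the fixed subscheme of $\phi^m$ in $\Spec R$. For odd $\ell$, Lemma \ref{lem:finite} shows that $R\Gamma(\CK_{\bar\rho,t})$ is a perfect complex of $\CO$-modules. After extending scalars to $\overline{\BQ}_\ell\cong\BC$, it splits according to the $\phi^m$-fixed local systems $\rho$ which lift $\bar\rho$. Let $\iota_\rho$ be the Euler characteristic of the summand indexed by $\rho$.

\begin{proposition}
\label{prop:index}
We have $\iota_\rho=\Tr(f,H_{\rho,t})$.
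\end{proposition}

\begin{proof}
We work over $\BC$. Put $t'=\phi^mt$, $M=\CM_t$ and $M'=\CM_{t'}$. Let $\widehat M$ be the base change of $M$ to the completed local ring of $\CC$ at $\rho$, whose maximal ideal we denote by $\fm$. Then $\iota_\rho$ is computed from the morphism $\phi^m:\widehat M\to M'$.

\medskip
\noindent\emph{Step 1: approximation by a holomorphic map.} Let $\CF$ be a cohomology sheaf of the derived restriction of $\CO_{\CZ_w}$ to $M'\times\widehat M$, and let $\Sigma$ be its scheme-theoretic support. Let $\mathcal J\subseteq\CO_\Sigma$ be the ideal cut out by the graph of $\phi^m$. By Lemma \ref{lem:weights}, the elements $\phi^{m*}a-a$ with $a\in\fm$ generate $\fm$. They are nilpotent modulo $\mathcal J$, so $\mathcal J\supseteq\fm^k\CO_\Sigma$ for some $k$.

By deformation to the normal cone, the Euler characteristic of the derived restriction of $\CF$ to the graph depends only on $\bigoplus_i\mathcal J^i\CF/\mathcal J^{i+1}\CF$, as a sheaf on the normal bundle of the graph. It therefore depends only on the equations of the graph modulo $\mathcal J^2$. Consequently $\iota_\rho$ does not change if we replace $\phi^m$ by a morphism $\psi$ which is congruent to it modulo a high power of $\fm$.

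Apply Artin's approximation theorem \cite[Theorem 1.12]{Ar} to the functor $A\mapsto\Hom(M\times_{\CC}\Spec A,M')$. It gives such a $\psi$ defined over an \'etale neighborhood of $\rho$. In particular, $\psi$ is holomorphic near $Z_{\rho,t}$ and agrees with $\phi^m$ on $Z_{\rho,t}$.

\medskip
\noindent\emph{Step 2: a topological Lefschetz formula.} Embed the germ of $\CC$ in its tangent space at $\rho$. By Lemma \ref{lem:weights}, we may choose a Hermitian norm for which the differential of $\phi^m$ is a strict contraction. With the notation \eqref{eqn:tube}, there is then $\lambda<1$ such that for small $\epsilon$,
$$\psi(B)\subseteq B',\qquad\text{where }B=B_{\epsilon,t},\quad B'=B_{\lambda\epsilon,t'} .$$
Let $D=\dim M$, and let $\eta$ be the class of $\CZ_w$ in the cohomology of $\CM^{(w)}$ with supports in $\CZ_w$. It has degree $2D$, and it is the lowest term of the localized Chern character of $\CO_{\CZ_w}$. The Riemann--Roch theorem with supports \cite[Chapter 18]{Fu} gives
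$$\iota_\rho=\int_B(\psi,1)^*\eta .$$
Since $\CZ_w$ lies over the diagonal of $\CC$, it does not meet $B'\times\partial B$. So $\eta$ restricts to a class in $H^{2D}(B'\times B,B'\times\partial B)$. By the K\"unneth formula and Poincar\'e duality, this class is a degree preserving operator $\eta_*:H^*(B)\to H^*(B')$, and the integral above equals $\Tr(\psi^*\eta_*)$.

Now keep $\epsilon$ fixed and move $t$ slightly, with $t'=w^{-1}t$. The manifolds $B$ and $B'$ vary in trivial bundles, and $\eta$ is defined on the whole family, so $\eta_*$ is constant. Over $\BT^\circ$ the cycle $\CZ_w$ is the graph of $w$, so $\eta_*$ is the inverse of \eqref{eqn:weyl}. Hence $\psi^*\eta_*=f^{-1}$ on $H_{\rho,t}$. Since $f$ is a rational operator of finite order, it has the same trace as $f^{-1}$.
\end{proof}

\subsection{Changing the eigenvalues}

Let $\BT^f$ be the group of tame points fixed by $f=w\phi^m$. It is the kernel of an isogeny $q^m\varsigma-1$ of $\BT$, where $\varsigma$ is a permutation of $J$.

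\begin{proposition}
\label{prop:change}
If $t,u\in\BT^f$ and $u$ has odd order, then $I(f,t)=I(f,tu)$.
\end{proposition}

\begin{proof}
The primary components of $u$ lie in $\BT^f$. So we may assume that the order of $u$ is a power of an odd prime $\ell\neq p$, and we use this prime to compute both sides. Since $u\equiv1$ modulo $\varpi$, the schemes $Y_{\bar\rho,t}$ and $Y_{\bar\rho,tu}$ have the same special fiber. The two morphisms $(\phi^m,1)$ to $\CM^{(w)}$ agree on this fiber. Both schemes are flat over $\CO$, and therefore
$$R\Gamma(\CK_{\bar\rho,t})\otimes^L_{\CO}\kappa\ \cong\ R\Gamma(\CK_{\bar\rho,tu})\otimes^L_{\CO}\kappa .$$
The Euler characteristic of a perfect complex of $\CO$-modules is the same on the special and on the generic fiber. We conclude by applying Proposition \ref{prop:index} and summing over all $\phi^m$-fixed $\bar\rho$.
\end{proof}

\begin{lemma}
\label{lem:generic exists}
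Let $m$ be large enough. For every $w\in W$ and every $t\in\BT^f$, there is $u\in\BT^f$ of odd order with $tu\in\BT^\circ$.
\end{lemma}

\begin{proof}
The complement of $\BT^\circ$ is the union of the kernels of finitely many non-trivial characters $\alpha$. The character group of $\BT^f$ is $X^*(\BT)/(q^m\varsigma-1)X^*(\BT)$. Suppose that $k\alpha=(q^m\varsigma-1)\beta$ with $k>0$. For a permutation invariant norm we get $k|\alpha|\geq(q^m-1)|\beta|$, with $\beta\neq0$. So the order of $\alpha$ on $\BT^f$ is at least a constant times $q^m$.

The exponent of $\BT^f$ divides $q^{m|J|!}-1$, and the largest power of $2$ dividing this number is $O(m)$. Hence the order of each $\alpha$ on the odd part of $\BT^f$ tends to infinity. The proportion of elements $u$ of odd order with $\alpha(tu)=1$ thus tends to $0$.
\end{proof}

\section{Bundles with a nilpotent endomorphism}

We now compute $I(f,t)$ for generic $t$, in terms of the analogue for curves of the loop-nilpotent stack. This completes the proof of the Lefschetz formula for large $m$.

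\subsection{Kac polynomials of the curve}
\label{sub:kac}

Fix an integer $e\geq n^2(2g+|S|)$. We call a vector bundle \emph{non-negative} if all its Harder--Narasimhan slopes are non-negative. A bundle of rank $n$ and degree $e$ which is not non-negative has two consecutive slopes which differ by more than $2g-2+|S|$. It is thus of the form
\begin{equation}
\label{eqn:split}
E=E'\oplus E'',\qquad E',E''\neq0,\qquad H^1\big(X,\mathcal{H}om(E'',E')(-S)\big)=0 .
\end{equation}

Let $G=\prod_{x\in S}\GL_n$, with the $\BF_q$-structure given by the action of Frobenius on $S$, and let $T=\BG_m^J$ be its diagonal torus. A set partition $\omega$ of $J$ determines the subtorus $T_\omega$ of elements which are constant on the blocks. Let $G_\omega\subseteq G$ be its centralizer.

Suppose that all blocks $B$ of $\omega$ are balanced. Let $\CN_\omega$ be the stack of collections $(E_B,u_B)_{B\in\omega}$, where $E_B$ is a non-negative bundle of the same rank as $B$, the degrees add up to $e$, and $u_B-1$ is a nilpotent endomorphism of $E_B$. This stack has finite type. Restriction to $S$ maps it to the stack of unipotent elements of $G_\omega$ modulo conjugation. Let $\Omega_\omega$ be the compactly supported $\ell$-adic cohomology of $\CN_\omega$ with coefficients in the pull-back of the Springer sheaf. If some block is not balanced, we put $\Omega_\omega=0$.

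The group $W\rtimes\phi^{\BZ}$ acts on $\bigoplus_\omega\Omega_\omega$ on the right. Here $W$ acts by relabeling the blocks and by the Springer action, and $\phi$ acts by geometric Frobenius. Let $f=w\phi^m$ with $m\geq1$, and let $T_f$ be the corresponding form of $T$ over $\BF_{q^m}$. Its group of rational points is
$$T^f=\{s\in T:\ s_{f(r)}=s_r^{q^m}\}.$$
If $f$ fixes $\omega$, then the trace formula for stacks \cite{Be} gives
\begin{equation}
\label{eqn:green}
\Tr(f,\Omega_\omega)=\sum_{(E,u)\in\CN_\omega^f}\frac{Q^{G_\omega}_{T_f}(u|_S)}{|\Aut(E,u)|},
\end{equation}
where $Q$ denotes the Green function, and the trace converges absolutely.

We order set partitions by refinement, with largest element $\{J\}$, and define
$$\CH=\bigoplus_{k\geq0}\ \bigoplus_{\omega_0<\dots<\omega_k=\{J\}}\Omega_{\omega_0}[k],\qquad A(f)=(q^m-1)\Tr(f,\CH).$$

Suppose that $\Fr^m$ fixes $S$ pointwise, and let $W_\mu\subseteq W$ be a Young subgroup. The trace of $\phi^m$ on the $W_\mu$-invariants of $\Omega_{\{J\}}$ counts non-negative parabolic bundles with flags of type $\mu$ and with a nilpotent endomorphism. Passing from $\Omega$ to $\CH$ is M\"obius inversion on set partitions, which acts on generating series as the plethystic logarithm. By the Krull--Schmidt theorem, $q^m-1$ times this logarithm counts absolutely indecomposable objects, as in \cite{Sc1}. Thus
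\begin{equation}
\label{eqn:kac}
A_\mu(m)=\frac1{|W_\mu|}\sum_{v\in W_\mu}A(v\phi^m)
\end{equation}
is the number of absolutely indecomposable parabolic bundles of type $\mu$ and degree $e$ over $\BF_{q^m}$. Note that these are automatically non-negative, by \eqref{eqn:split}.

Let $\CI_\mu$ be a complex character variety with generic semisimple local monodromy, whose eigenvalues have multiplicities $\mu$. There is a Laurent polynomial $\BH_\mu(q,z,\alpha_1,\dots,\alpha_g)$, built from Macdonald polynomials \cite{HLV1,Me1}, with the following two properties.
\begin{itemize}[leftmargin=*]
\item In any degree, the number $A_\mu(m)$ equals $\BH_\mu(q^m,1,\alpha_1^m,\dots,\alpha_g^m)$, where $\alpha_i$ and $q/\alpha_i$ are the eigenvalues of Frobenius on $H^1(X)$ \cite{Me2}.
\item Up to a power of $y$, the $E$-polynomial of $\CI_\mu$ is $\BH_\mu(y,y^{-1},1,\dots,1)$ \cite{HLV1}.
\end{itemize}
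Thus $A_\mu(m)$ is a finite sum of exponentials in $m$, and its value at $0$ is
\begin{equation}
\label{eqn:kac at zero}
A_\mu(0)=\BH_\mu(1,\dots,1)=\chi(\CI_\mu).
\end{equation}

\subsection{Generic eigenvalues}

\begin{proposition}
\label{prop:generic}
If $f=w\phi^m$ and $t\in\BT^f\cap\BT^\circ$, then $I(f,t)=\sgn(w)A(f)$.
\end{proposition}

\begin{proof}
We take $\BF_{q^m}$ as the ground field, so that $m=1$. Every $\rho$ with eigenvalues $t$ is irreducible, and $Z_{\rho,t}$ is a point. So $I(f,t)$ is the number of $\phi$-fixed local systems with eigenvalues $t$.

By local class field theory, $t$ gives a character $\vartheta$ of $T^f$. For an $f$-stable set partition $\omega$, this character is trivial on $T^f_\omega=T_\omega\cap T^f$ if and only if $\prod_{r\in B}t_r=1$ for all blocks $B$. If the blocks are balanced, this happens exactly when $\omega=\{J\}$. Moreover, $\vartheta$ is in general position, so
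$$\tau=\sgn(w)R^G_{T_f}(\vartheta)$$
is an irreducible representation of $G(\BF_q)$ \cite{DL}.

Let $F$ be the function field of $X_0$. Inflate $\tau$ to the standard maximal compact subgroup $K$ of $\GL_n(\mathbb A_F)$. Consider the space of $K$-equivariant functions
\begin{equation}
\label{eqn:forms}
\GL_n(F)\backslash\GL_n(\mathbb A_F)\longrightarrow\tau .
\end{equation}
At a closed point of $S$, the corresponding factor of $\tau$ is induced from pairwise distinct cuspidal representations, and is a type of depth zero. Its dual occurs in an irreducible smooth representation if and only if the Langlands parameter is tame with eigenvalues $t$, and it then occurs exactly once \cite{SZ,BH}. (The opposite normalization of class field theory replaces $\vartheta$ by $\vartheta^{-1}$, which does not affect the argument.)

Every function \eqref{eqn:forms} is cuspidal. To see this, let $MN$ be a proper standard parabolic subgroup of $\GL_n$, and let $Z_M$ be the center of $M$. On $M(\mathbb A_F)$, the constant term along $N$ takes values in the Harish-Chandra restriction of $\tau$. These values are fixed by the group of constants $Z_M(\BF_q)\subseteq M(F)\cap K$. But $Z_M(\BF_q)$ acts on the Harish-Chandra restriction through the characters $\vartheta|_{T^f_\omega}$ for balanced $\omega\neq\{J\}$, and these are non-trivial.

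By the Langlands correspondence, each $\phi$-fixed $\rho$ thus contributes one family of unramified twists of a cuspidal representation to \eqref{eqn:forms}, and nothing else contributes. Fix an idele of degree $1$. As $\rho$ is irreducible, its family has exactly $n$ members on which this idele acts trivially, and twisting permutes them simply transitively. So each $\rho$ contributes one dimension to the functions supported in degree $e$. We conclude that
$$I(f,t)=\sum_{\deg E=e}\dim\tau^{\Aut E}=\sgn(w)\sum_{\deg E=e}\frac1{|\Aut E|}\sum_{a\in\Aut E}R^G_{T_f}(\vartheta)(a|_S).$$
If $E$ is as in \eqref{eqn:split}, then the image of $\Aut E$ in $G(\BF_q)$ contains a unipotent radical together with the corresponding group $Z_M(\BF_q)$. So $\tau^{\Aut E}=0$, and we may restrict the sum to non-negative bundles.

Decompose $E$ into the generalized eigenbundles of $a$. The character formula \cite[Theorem 4.2]{DL} and \eqref{eqn:green} give
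$$I(f,t)=\sgn(w)\sum_{s\in T^f}\vartheta(s)\Tr(f,\Omega_{\omega(s)}),$$
where $\omega(s)$ is the partition of $J$ into the fibers of $s$. Define $\Psi$ on the poset of $f$-stable set partitions by
$$\Tr(f,\Omega_\omega)=\sum_{\omega'\leq\omega}\Psi(\omega').$$
A coarsening of a balanced partition is balanced, so $\Psi$ is supported on balanced partitions. Therefore
$$I(f,t)=\sgn(w)\sum_{\omega}\Psi(\omega)\sum_{s\in T^f_\omega}\vartheta(s)=\sgn(w)(q-1)\Psi(\{J\}).$$
Finally, the expression of the M\"obius function as an alternating count of chains gives $\Psi(\{J\})=\Tr(f,\CH)$.
\end{proof}

\subsection{The Lefschetz formula}
\label{sub:formula}

\begin{theorem}
\label{thm:lefschetz}
For every $f=w\phi^m$ with $m\geq1$, and every tame $t$ with $ft=t$, we have
$$\sum_{\phi^m\rho=\rho}\Tr(f,H_{\rho,t})=\sgn(w)A(f).$$
\end{theorem}

\begin{proof}[Proof for large $m$]
Combine Lemma \ref{lem:generic exists} with Propositions \ref{prop:change} and \ref{prop:generic}.
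\end{proof}

Only this case is used in the proof of Theorem \ref{thm:main}. The remaining values of $m$ are treated at the end of Subsection \ref{sub:induction}. Theorem \ref{thm:intro lefschetz} is the case $f=\phi$, by \eqref{eqn:kac}.

\section{Proof of Deligne's conjecture}

We isolate the irreducible local systems in Theorem \ref{thm:lefschetz} by induction. The same recursion will be seen to hold for Euler characteristics of complex character varieties.

\subsection{Lefschetz functions}

\begin{lemma}
\label{lem:borel}
Let $\nu(m)=\sum_ia_i\beta_i^m$ be a countable sum, with $a_i\in\BZ$ and $\sum|a_i\beta_i|<\infty$. Suppose that each $\beta_i$ is algebraic, and that all its conjugates have absolute value $q^{k_i/2}$ for some $k_i\in\BZ$. If the numbers $\nu(m)$ are rational with bounded denominators for large $m$, then $\nu$ is a Lefschetz function. Moreover, for all $m\geq1$ and all primes $r$, we have
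$$\nu(m)\in\BZ\qquad\text{and}\qquad\nu(mr)\equiv\nu(m)\pmod r .$$
\end{lemma}

\begin{proof}
We may assume that the $\beta_i$ are distinct and that the $a_i$ are non-zero. The series $\sum_{m\geq1}\nu(m)z^m=\sum a_i\beta_iz/(1-\beta_iz)$ is meromorphic on $\BC$. Up to a scalar and a polynomial, it has integer coefficients. By \'E.~Borel's theorem it is a rational function, so the sum over $i$ is finite. By Fatou's lemma the $\beta_i$ are algebraic integers. The collection $(a_i,\beta_i)$ is stable under Galois conjugation, so $\nu(m)\in\BZ$ for all $m$. Finally, $\nu(mr)\equiv\nu(m)^r\equiv\nu(m)$ modulo $r$.
\end{proof}

In the next lemma, $t$ is a tame point and $W_\mu$ is a Young subgroup fixing $t$. We also fix an element $f_0=w_0\phi$ which fixes $t$ and normalizes $W_\mu$. Integrals are taken with respect to the compactly supported Euler characteristic.

\begin{lemma}
\label{lem:configurations}
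Let $\mathcal D$ be a finite $\phi$-stable set of local data of ranks at most $n$. Assume that Theorem \ref{thm:main} holds for each $\delta\in\mathcal D$, over the smallest extension of $\BF_q$ whose Frobenius fixes $\delta$. Let $\CC_{\mathcal D}\subseteq\CC(\BC)$ consist of the points all of whose constituents have local monodromy in $\mathcal D$. Then
$$\Delta(m)=\sum_{\rho\in\CC_{\mathcal D},\ \phi^m\rho=\rho}\Tr(f_0^m,H^\mu_{\rho,t})$$
is a Lefschetz function, and $\Delta(0)=\int_{\CC_{\mathcal D}}\dim H^\mu_{\rho,t}\,d\chi$.
\end{lemma}

\begin{proof}
By assumption, there is a finite-dimensional super vector space $V=\bigoplus_{\delta\in\mathcal D}V_\delta$ with an automorphism $\phi$ whose eigenvalues are Weil integers, such that
$$\phi V_\delta=V_{\phi\delta},\qquad\Tr(\phi^m,V_\delta)=N_m(\delta)\ \text{ if }\phi^m\delta=\delta,\qquad\Tr(1,V_\delta)=\chi(\CI(\delta)).$$
We treat the $\rho$ with exactly $k$ distinct constituents, for a fixed $k$. For a label $c=(\delta_i,m_i)_{i=1}^k$, let $\mathrm{Conf}_c$ be the set of $k$-tuples of distinct irreducible $\phi$-periodic local systems with local data $\delta_1,\dots,\delta_k$. Let $\mathrm{Conf}^{\BC}_c\subseteq\prod\CI(\delta_i)$ be the variety of tuples of distinct complex local systems. Put
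$$V_c=\bigoplus_{s\geq0}\ \bigoplus_{\omega_0<\dots<\omega_s}\Big(\bigotimes_{B\in\omega_s}V_{\delta_B}\Big)[s].$$
The inner sum is over chains of set partitions of $\{1,\dots,k\}$ such that $\omega_0$ is discrete and $\delta_i$ takes a constant value $\delta_B$ on each block $B$ of $\omega_s$.

The group $S_k\times\phi^{\BZ}$ acts on $\bigoplus_cV_c$. Suppose that $\varsigma\phi^m$ fixes $c$, where $\varsigma\in S_k$. Inclusion-exclusion over the diagonals gives
\begin{equation}
\label{eqn:conf}
\Tr(\varsigma\phi^m,V_c)=\begin{cases}\big|(\mathrm{Conf}_c)^{\varsigma\phi^m}\big|&\text{if }m\geq1,\\ \chi\big((\mathrm{Conf}^{\BC}_c)^{\varsigma}\big)&\text{if }m=0.\end{cases}
\end{equation}
If $\mathrm{Conf}_c$ is empty, then the first line forces $\Tr(1,V_c)=0$, and hence $\chi(\mathrm{Conf}^{\BC}_c)=0$. Such labels contribute neither to $\Delta$ nor to the integral, and we discard them.

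By Proposition \ref{prop:fibers}, the space $H^\mu_c=H^\mu_{\rho,t}$ depends only on $c$. The group $S_k\times f_0^{\BZ}$ acts on $\bigoplus_cH^\mu_c$ by permuting tautological classes, so it acts through a finite quotient. Ordering the constituents of each $\rho$ in all possible ways, we find that their contribution to $\Delta(m)$ is
$$\frac1{k!}\sum_{\varsigma\in S_k}\ \sum_{\varsigma\phi^mc=c}\Tr(\varsigma f_0^m,H_c^\mu)\Tr(\varsigma\phi^m,V_c)=\Tr\Big((f_0\otimes\phi)^m,\Big(\bigoplus_cH^\mu_c\otimes V_c\Big)^{S_k}\Big).$$
This is a Lefschetz function. At $m=0$ only $\varsigma=1$ contributes, by \eqref{eqn:conf}. The value at $0$ is therefore $\frac1{k!}\sum_c\dim H^\mu_c\cdot\chi(\mathrm{Conf}^{\BC}_c)$, which is the corresponding part of the integral.
\end{proof}

\subsection{Euler characteristics}

\begin{proposition}
\label{prop:euler}
Let $t\in\BT(\BC)$ have entries of absolute value $1$, and let $W_\mu$ be a Young subgroup fixing $t$. Then
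$$\int_{\CC(\BC)}\dim H^\mu_{\rho,t}\,d\chi=\chi(\CI_\mu).$$
\end{proposition}

\begin{proof}
If $g\geq1$, rescaling the generator $a_1$ defines an action of $\BC^*$. It preserves labels and has finite stabilizers, so both sides vanish. We may thus assume that $g=0$.

Consider the $W$-equivariant complex $\CF=R\ev_!\BQ$ on $\BT$. By Subsection \ref{sub:weyl}, the integral equals
$$\frac1{|W_\mu|}\sum_{v\in W_\mu}\sgn(v)\Tr(v,\CF_t).$$
There is a unitary point whose stabilizer is exactly $W_\mu$, and at which $\prod_{r\in B}t_r\neq1$ for all balanced $B\neq\varnothing,J$ \cite[Section 2.1]{HLV1}. At this point all representations are irreducible, and the integral is $\chi(\CI_\mu)$ by Lemma \ref{lem:springer}. So it suffices to prove that $\Tr(v,\CF_t)$ is the same at all unitary points $t$ fixed by $v$.

\medskip
\noindent\emph{Step 1: the cohomology sheaves of $\CF$ are locally constant near $t$.} Write $t_r=\exp(-2\pi\sqrt{-1}\,\xi_r)$ with $\xi_r\in[0,1)$. Put $d=-\sum\xi_r$ and $\alpha=\xi+\epsilon\theta$ for small $\epsilon>0$. Consider the moduli space of $\alpha$-stable parabolic logarithmic $\lambda$-connections of degree $d$ with full flags. The parameter $\lambda$ and the eigenvalues of the residues map it to the vector space
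$$\Big\{(\lambda,\xi')\in\BC\times\BC^J:\ \lambda d+\sum\xi'_r=0\Big\}.$$
The weights $\alpha$ are generic, so this map is smooth \cite{In}. The scaling action of $\BC^*$ has weight $1$ on the base, has limits at $0$ \cite{Si}, and has projective fixed locus \cite{Yo}. For such a family, restriction to every fiber is an isomorphism in cohomology \cite[Appendix B]{HLV1}. By Poincar\'e duality on the fibers, its direct images with compact support are constant sheaves.

For $\lambda=1$ and $\xi'$ near $\xi$, no two eigenvalues differ by a non-zero integer. Deligne's canonical extension then identifies connections with local systems, analytically in families. On both sides, a flag amounts to a flag in each sum of generalized eigenspaces for a cluster of nearby eigenvalues. Within a cluster, $\alpha$ and $\theta$ define the same order.

The subconnection attached to a subrepresentation $V'$ has degree $-\xi'(B)$, where $B=B(V')$. This is an integer close to $-\xi(B)$, and is thus equal to it when $\xi'$ is close enough to $\xi$. The parabolic degree of the subconnection is therefore $\epsilon\theta(B)$, so the two notions of stability agree. Hence the family $\ev$ is isomorphic near $t$ to a restriction of the family above.

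\medskip
\noindent\emph{Step 2: monodromy.} Choose a dense $W$-stable open subscheme $\BT'\subseteq\BT^\circ$, over $\BZ[1/b]$ for a suitable $b$, on which the $\ell$-adic version of $\CF$ has lisse cohomology. It defines a virtual representation of the fundamental group of $\BT'/W$. By Step 1, $\Tr(v,\CF_t)$ is the trace of a loop in $(\BT'/W)(\BC)$ near the image of $t$, whose class in $W$ is $v$.

The trace of Frobenius at an $\BF_r$-point of $\BT'/W$ is the number of points of a character variety with generic regular semisimple conjugacy classes. By \cite{Le}, it equals $P_v(r)$, where the polynomial $P_v$ depends only on the conjugacy class $v$ of Frobenius in $W$. By Chebotarev's theorem, the trace of any element of class $v$ is the value of $P_v$ at its cyclotomic character. Hence $\Tr(v,\CF_t)=P_v(1)$, which does not depend on $t$.
\end{proof}

\subsection{The induction}
\label{sub:induction}

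\begin{proof}[Proof of Theorem \ref{thm:main}]
We argue for all finite ground fields at once, by induction on $n$ and then on $\sum_x\dim C_x$. We may assume that the product of all the eigenvalues of $\fR$ is $1$, since otherwise there are no local systems. Let $t$ be an ordering of these eigenvalues.

For each $(x,\xi)$, divide the set $\{j:t_{x,j}=\xi\}$ into blocks whose sizes form the transpose of $\fR(x,\xi)$. Let $W_\mu$ be the resulting Young subgroup. Since $\phi$ fixes $\fR$, there is an element $f_0=w_0\phi$ which fixes $t$ and permutes the blocks. Define
$$\Theta(m)=\sgn(w_0)^m(q^m-1)\Tr(f_0^m,\CH^{W_\mu}).$$
Apply Theorem \ref{thm:lefschetz} to the elements $vf_0^m$, multiply by $\sgn(v)$ and average over $v\in W_\mu$. For large $m$, we obtain
\begin{equation}
\label{eqn:average}
\sum_{\phi^m\rho=\rho}\Tr(f_0^m,H^\mu_{\rho,t})=\Theta(m).
\end{equation}
The left-hand side is an integer, so $\Theta$ is a Lefschetz function by Lemma \ref{lem:borel}. For sufficiently divisible $m$, we have $\Theta(m)=A_\mu(m)$. Thus $\Theta(0)=\chi(\CI_\mu)$, by \eqref{eqn:kac at zero}.

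Consider the local data whose eigenvalues at each point occur among those of $\fR$. Let $\mathcal D$ consist of those of rank less than $n$, together with those of rank $n$ which lie in the closure of $\fR$ and differ from $\fR$. By the induction hypothesis, Lemma \ref{lem:configurations} applies to $\mathcal D$.

By Lemma \ref{lem:springer}, a point $\rho\notin\CC_{\mathcal D}$ contributes to \eqref{eqn:average} only if it is irreducible with local monodromy $\fR$. In this case $H^\mu_{\rho,t}$ is a line. The element $f_0$ acts on it by a sign $\varepsilon$, which does not depend on $\rho$ by Proposition \ref{prop:fibers}. So for large $m$, we have
\begin{equation}
\label{eqn:recursion}
N_m(\fR)=\nu(m),\qquad\text{where}\quad\nu(m)=\varepsilon^m\big(\Theta(m)-\Delta(m)\big),
\end{equation}
and $\nu$ is a Lefschetz function.

Now let $m\geq1$ be arbitrary, and let $r$ be a large prime. On the finite set counted by $N_{mr}(\fR)$, the orbits of $\phi^m$ have size $1$ or $r$. Together with Lemma \ref{lem:borel}, this gives
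$$N_m(\fR)\equiv N_{mr}(\fR)=\nu(mr)\equiv\nu(m)\pmod r .$$
Since $r$ is arbitrarily large, \eqref{eqn:recursion} holds for all $m\geq1$.

Lemma \ref{lem:configurations}, Proposition \ref{prop:euler} and Lemma \ref{lem:springer} now give
$$N_0(\fR)=\chi(\CI_\mu)-\Delta(0)=\int_{\CC(\BC)\setminus\CC_{\mathcal D}}\dim H^\mu_{\rho,t}\,d\chi=\chi(\CI(\fR)),$$
which proves (b).

It remains to divide by $h_m=|\mathrm{Pic}^0(X_0)(\BF_{q^m})|$. This is the order of the group of $\phi^m$-fixed rank one local systems on $X$. This group acts by tensor product on the set counted by $N_m(\fR)$. Taking determinants shows that the stabilizers are killed by $n$, so $n^{2g}N_m(\fR)/h_m$ is an integer. On the other hand,
$$h_m^{-1}=q^{-gm}\prod_\alpha(1-\alpha^{-m})^{-1},$$
where $\alpha$ runs over the eigenvalues of Frobenius on $H^1(X)$. Expanding the geometric series, we see that Lemma \ref{lem:borel} applies to $N_m(\fR)/h_m$.
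\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:lefschetz}]
We now know Theorem \ref{thm:main} for all local data. Apply Lemma \ref{lem:configurations} over $\BF_{q^m}$, with $f_0=f$ and $W_\mu$ trivial. It shows that $I(f^k,t)$ is a finite sum of exponentials in $k$. The function $\sgn(w)^kA(f^k)$ is an absolutely convergent sum of exponentials in $k$, and the two functions agree for large $k$. Their generating series thus have the same poles and residues. So they agree for all $k\geq1$.
\end{proof}

\section{Examples}

The recursion \eqref{eqn:recursion} involves only Kac polynomials of the curve and traces on the cohomology of quiver varieties. We illustrate it by recovering two known formulas.

\subsection{Four points on the projective line}

Let $X_0=\BP^1$ and $n=2$. Let $S$ consist of four rational points, and take $t=1$. There are $q+5$ absolutely indecomposable parabolic bundles of a given degree.

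The only reducible $\rho$ is the trivial one. Its quiver is of affine type $D_4$, and its dimension vector is the minimal imaginary root. The corresponding Kac polynomial is $q+4$, so this point has multiplicity $5$. An irreducible $\rho$ has non-trivial monodromy at all four points, and has multiplicity $1$. Theorem \ref{thm:intro lefschetz} shows that there are exactly $q$ of these, in agreement with \cite{DF}.

\subsection{Drinfeld's formula}

Let $g\geq1$ and $n=2$. Let $S$ be one rational point, and take $t=1$ and $W_\mu=S_2$. Put $h=|\mathrm{Pic}^0(X_0)(\BF_q)|$, and let $A_2$ be the number of absolutely indecomposable bundles of rank $2$ and given degree.

For $\rho=L_1\oplus L_2$, the quiver is a triangle whose edges have multiplicities $2g-2$, $1$ and $1$. Put $a=c_1(\CW_1)-c_1(\CW_2)$ and $b=c_1(\CL_1)-c_1(\CL_2)$. Then
$$H_{\rho,t}=\BQ[a,b]\big/\big(b^2-a^2,\ a^{2g-1},\ a^{2g-2}b\big),$$
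and $H^\mu_{\rho,t}$ has the basis $b,ba,\dots,ba^{2g-3}$. The trace of $\phi$ is $2g-2$ if it fixes $L_1$ and $L_2$, and $0$ if it exchanges them.

For $\rho=L^{\oplus2}$, the action of $\phi$ is trivial. By \cite{HLV2}, the dimension of $H^\mu_{\rho,t}$ is the value at $1$ of the Kac polynomial of the $g$-loop quiver in dimension $2$, which is $g$. The number of $\phi$-fixed irreducible local systems of rank $2$ on $X$ is therefore
$$A_2-(2g-2)\binom h2-gh=A_2-(g-1)h^2-h .$$
This is the formula of \cite{Dr1}, in the form given in \cite{Yu1}.

\begin{thebibliography}{HLV2}
\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Be]{Be} K. Behrend, \emph{Derived $\ell$-adic categories for algebraic stacks}, Mem. Amer. Math. Soc. 163 (2003).
\bibitem[BGV]{BGV} R. Bocklandt, F. Galluzzi, F. Vaccarino, \emph{The Nori--Hilbert scheme is not smooth for 2-Calabi--Yau algebras}, J. Noncommut. Geom. 10 (2016).
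\bibitem[BH]{BH} C. Bushnell, G. Henniart, \emph{Explicit functorial correspondences for level zero representations of $p$-adic linear groups}, J. Number Theory 131 (2011).
\bibitem[BS]{BS} T. Bozec, O. Schiffmann, \emph{Counting absolutely cuspidals for quivers}, Math. Z. 292 (2019).
\bibitem[CBS]{CBS} W. Crawley-Boevey, P. Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem}, Adv. Math. 201 (2006).
\bibitem[CBV]{CBV} W. Crawley-Boevey, M. Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. 155 (2004).
\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[Da]{Da} B. Davison, \emph{The integrality conjecture and the cohomology of preprojective stacks}, J. Reine Angew. Math. 804 (2023).
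\bibitem[De1]{De1} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De2]{De2} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015).
\bibitem[DF]{DF} P. Deligne, Y. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013).
\bibitem[DH]{DH} B. Davison, L. Hennecart, \emph{Tautological generation of preprojective BPS cohomology}, arXiv:2611.16036.
\bibitem[DHS]{DHS} B. Davison, L. Hennecart, S. Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, arXiv:2303.12592.
\bibitem[dJ]{dJ} A. J. de Jong, \emph{A conjecture on arithmetic fundamental groups}, Israel J. Math. 121 (2001).
\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[Dr1]{Dr1} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).
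\bibitem[Dr2]{Dr2} V. Drinfeld, \emph{On a conjecture of Kashiwara}, Math. Res. Lett. 8 (2001).
\bibitem[Fl]{Fl} Y. Flicker, \emph{Counting rank two local systems with at most one, unipotent, monodromy}, Amer. J. Math. 137 (2015).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{On de Jong's conjecture}, Israel J. Math. 157 (2007).
\bibitem[HLV1]{HLV1} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. 160 (2011).
\bibitem[HLV2]{HLV2} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. 177 (2013).
\bibitem[In]{In} M. Inaba, \emph{Moduli of parabolic connections on curves and the Riemann--Hilbert correspondence}, J. Algebraic Geom. 22 (2013).
\bibitem[JN]{JN} S. Jindal, A. Negu\c{t}, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.
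\bibitem[KS]{KS} D. Kaplan, T. Schedler, \emph{Multiplicative preprojective algebras are 2-Calabi--Yau}, Algebra Number Theory 17 (2023).
\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[Le]{Le} E. Letellier, \emph{Character varieties with Zariski closures of $\GL_n$-conjugacy classes at punctures}, Selecta Math. 21 (2015).
\bibitem[Li]{Li} D. Litt, \emph{Arithmetic representations of fundamental groups, II: finiteness}, Duke Math. J. 170 (2021).
\bibitem[Me1]{Me1} A. Mellit, \emph{Integrality of Hausel--Letellier--Villegas kernels}, Duke Math. J. 167 (2018).
\bibitem[Me2]{Me2} A. Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers}, Ann. of Math. 192 (2020).
\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
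\bibitem[NSS]{NSS} A. Negu\c{t}, F. Sala, O. Schiffmann, \emph{Shuffle algebras for quivers as quantum groups}, arXiv:2111.00249.
\bibitem[Sc1]{Sc1} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).
\bibitem[Sc2]{Sc2} O. Schiffmann, \emph{Kac polynomials and Lie algebras associated to quivers and curves}, Proc. ICM 2018.
\bibitem[Se]{Se} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).
\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224.
\bibitem[Si]{Si} C. Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. 522 (2010).
\bibitem[SZ]{SZ} P. Schneider, E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999).
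\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Ya]{Ya} D. Yamakawa, \emph{Geometry of multiplicative preprojective algebra}, Int. Math. Res. Pap. (2008).
\bibitem[Yo]{Yo} K. Yokogawa, \emph{Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves}, J. Math. Kyoto Univ. 33 (1993).
\bibitem[Yu1]{Yu1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).
\bibitem[Yu2]{Yu2} H. Yu, \emph{Rank 2 $\ell$-adic local systems and Higgs bundles over a curve}, preprint (2023).
\bibitem[Yu3]{Yu3} H. Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, preprint (2023).
\end{thebibliography}

\end{document}
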